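\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[subsection]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[theorem]{Definition}
\def\C{\mathbb C}\def\Z{\mathbb Z}\def\Q{\mathbb Q}\def\PP{\mathbb P}
\def\WP{\mathbb{WP}}\def\g{\mathfrak g}\def\h{\mathfrak h}
\def\cA{\mathcal A}\def\cB{\mathcal B}\def\cF{\mathcal F}\def\cG{\mathcal G}
\def\cH{\mathcal H}\def\cL{\mathcal L}\def\cM{\mathcal M}\def\cO{\mathcal O}
\def\cR{\mathcal R}\def\cX{\mathcal X}
\def\sK{\mathsf K}\def\sO{\mathsf O}\def\ov{\overline}
\def\ad{\operatorname{ad}}\def\Ad{\operatorname{Ad}}
\def\Proj{\operatorname{Proj}}\def\dv{\operatorname{div}}

\title{Principal Bundles Over Curves with Nodes and Cusps:\\
Theta Functions and Moduli}
\author{Claude}
\date{Autonomous unpublished manuscript}
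\begin{document}
\maketitle

\section*{Introduction}

Let $G$ be a simple and simply connected complex group of rank $r$, with Lie algebra $\g$. Let $g_0=1,g_1,\dots,g_r$ be the coefficients of the relation among the affine simple coroots. Semistable $G$-bundles on an elliptic curve are parametrized by a weighted projective space with weights $g_i$. Friedman and Morgan \cite{FM} extended this space across the nodal and cuspidal fibers of a Weierstrass fibration by their parabolic construction, with one exception: $E_8$ on a cuspidal curve. They left the exception unexplained, and they asked for intrinsic notions of semistability and S-equivalence on a singular curve which would account for their bundles. Our goal is to show that their dichotomy holds for curves of every genus, and to use this to supply such notions.

By a \textsl{curve} we mean a connected projective curve with at most nodes and ordinary cusps. The stack of $G$-bundles on a curve $C$, with Borel reductions at some smooth points, carries line bundles $\cL(k,\vec\lambda)$, indexed by a level $k$ and by dominant weights $\lambda_j$ of level at most $k$. Their sections are the \textsl{theta functions}. We prove the following for every $G$ not of type $E_8$.
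\begin{enumerate}
\item[(i)] \emph{The Verlinde formula holds on every curve} (Theorem~\ref{main}). If $C$ has arithmetic genus $p_a$ and $(S_{\lambda\mu})$ is the modular matrix at level $k$, then
$$h^0\bigl(\cL(k,\vec\lambda)\bigr)=\sum_\mu S_{0\mu}^{2-2p_a}\prod_j\frac{S_{\lambda_j\mu}}{S_{0\mu}}.$$
Thus conformal blocks form vector bundles on the stack of all such curves.
\item[(ii)] \emph{The moduli spaces of semistable $G$-bundles on smooth curves extend to a flat projective family over every family of curves} (Theorem~\ref{moduli}). The fibers are the projective spectra of the rings of theta functions. They are irreducible and normal, with rational singularities.
\item[(iii)] \emph{Call a bundle semistable if some theta function of positive level is nonzero at it. This is an open condition in families, and in genus one it recovers the Friedman--Morgan space} (Corollary~\ref{ss}).
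\end{enumerate}
In particular, both conformal blocks and the moduli spaces extend over Schubert's stack of pseudostable curves \cite{Sch}. For $E_8$, statement (i) fails at level one, for a simple reason. On a cuspidal cubic, the constant and the Killing form are theta functions of level one for every $G$, whereas only one of the $g_i$ equals one for $E_8$.

For nodal curves, (i) comes from the work of Tsuchiya, Ueno and Yamada \cite{TUY} and its geometric interpretation by Belkale and Fakhruddin \cite{BF}. The latter authors point to the Hassett--Keel program as a possible setting for a further theory. On stable curves, finite generation was proved for $SL_n$ by Belkale and Gibney \cite{BG} and by Moon and Yoo \cite{MY}, for symplectic groups by Wilson \cite{Wi}, and for classical groups by Zhang and Zhou \cite{ZZ}. Our concern is the cusp. There (i) is a statement about coinvariants at colliding points, of the kind established for $\mathfrak{sl}_2$ in \cite{FKLMM}. It is related to, but different from, the comparison between Zhu's algebra and the $C_2$-algebra, where Gaberdiel and Gannon \cite{GG} also found $E_8$ to be exceptional. For that comparison in types $A$ and $C$, see \cite{FFL,FL}.

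The basic idea is as follows. A bundle on a cuspidal curve is a bundle on the normalization together with a point of an affine space modelled on $\g$. When a node becomes a cusp, new theta functions can appear if the limit of the moduli spaces contains a divisor which is not seen by bundles. Such a divisor would give a valuation at infinity on $\g$ of log discrepancy at most one. We show that there is none. The discrepancy is estimated on a Cartan subalgebra, up to an error which is the dimension of a simultaneous affine Springer fiber, and the Friedman--Morgan space controls what remains. The passage from this estimate to theta functions uses vanishing theorems and \cite{BCHM}, in the spirit of \cite{dFH}. The device of adding marked points to obtain a variety of Fano type comes from \cite{MY,ZZ}.

The paper is arranged as follows. Section 1 reduces (i) to a lifting problem in genus one. Section 2 contains the estimate at infinity. In Section 3 we prove a positivity property of the vacuum representation over moduli of parabolic bundles. Section 4 deduces finite generation, and Section 5 solves the lifting problem. Section 6 treats families and semistability.

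Several questions remain open. In higher genus the moduli space can have points which are not represented by bundles, and we give no modular description of them. We do not construct a substitute for $E_8$ over the cuspidal locus. It would also be interesting to know which groups satisfy (i) on curves with tacnodes or triple points.

\section{Theta functions on singular curves}

Let $H$ be a Cartan subgroup with Lie algebra $\h$ and Weyl group $W$. We identify $\h$ with $\h^*$ so that long roots have norm $2$. Let $N$ be the number of positive roots, $\rho$ their half sum, and $h=\sum_{i=0}^rg_i$ the dual Coxeter number. Let $P_k$ be the set of dominant weights of level at most $k$, and $\cH^k_\lambda$ the integrable highest weight module of $\widehat{\g((z))}$ attached to $\lambda\in P_k$. The letter $e$ denotes an arbitrary conjugate of a long root vector. For the theory over smooth curves we refer to \cite{Ku}.

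\subsection{Factorization through the normalization}

Let $\cX(C)$ be the stack of $G$-bundles on $C$ with Borel reductions at the marked points, and let $\widetilde C$ be the normalization. The morphism $\cX(C)\to\cX(\widetilde C)$ is a fiber bundle. Its fiber has a factor $G$ for each node and a factor $\g$ for each cusp \cite[\S3]{FM}. We define $\cL(k,\vec\lambda)$ by pullback, using level $k$ on each component of $\widetilde C$. Set
$$\cB^k_\lambda=\{\phi\in\cH^k_\lambda:(\g+z^2\g[z])\phi=0\}.$$

\begin{lemma}\label{factor}
There is a decomposition
$$H^0\bigl(\cX(C);\cL(k,\vec\lambda)\bigr)=\bigoplus_{\vec\mu,\vec\nu}H^0\bigl(\cX(\widetilde C);\cL(k,\vec\lambda,\vec\mu,\vec\mu^*,\vec\nu^*)\bigr)\otimes\bigotimes_j\cB^k_{\nu_j},$$
where $\vec\mu$ and $\vec\nu$ label the nodes and the cusps by elements of $P_k$.
\end{lemma}
\begin{proof}
Add to $\cX(\widetilde C)$ a formal trivialization at each point over a singularity. The sections over the resulting stack form a smooth integrable module of level $k$ for each of the loop algebras. This module is a direct sum of tensor products of the $\cH^k_\mu$. Taking highest weight vectors identifies the multiplicity spaces with spaces of theta functions on $\widetilde C$. The sections over $\cX(C)$ are the invariants of the groups $G(\widehat\cO_{C,x})$. At a node these select pairs of dual weights, and at a cusp they give $\cB^k_\nu$.
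\end{proof}

Let $N_{\lambda\mu}^\nu$ be the fusion coefficients. By the Verlinde formula on $\widetilde C$, statement (i) of the introduction is equivalent to
\begin{equation}\label{goal}
\dim\cB^k_\lambda=\sum_{\mu\in P_k}N_{\lambda\mu}^\mu\qquad\text{for all }\lambda\in P_k.
\end{equation}

\begin{lemma}\label{vacuum}
\begin{enumerate}
\item[\rm(i)] The space $\cB^k_0$ is the space of invariant polynomials on $\g$ killed by all $\partial_e^{k+1}$. In particular, \eqref{goal} fails for $E_8$ and $k=1$.
\item[\rm(ii)] Let $V$ be a finite-dimensional $\g[z]/z^2\g[z]$-module generated by $\g$-invariant vectors killed by all $(ze)^{k+1}$. Then $V^*$ embeds in a sum of copies of $\cH^k_0$.
\end{enumerate}
\end{lemma}
\begin{proof}
The standard presentation of $\cH^k_0$ shows that its coinvariants under $z^{-2}\g[z^{-1}]$ are $S(\g)/(e^{k+1})$. By the contravariant form, the submodule killed by $z^2\g[z]$ is the dual space of polynomials, on which $z\g$ acts by differentiation. This gives (ii) and the first part of (i). The constant and the Killing form lie in $\cB^1_0$, while $P_1=\{0\}$ for $E_8$.
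\end{proof}

\subsection{From the node to the cusp}\label{family}

Let $C_t$ be the cubic obtained from $\PP^1$ by contracting the subscheme $z(z-t)=0$ to a point. Here $t$ lies in an affine neighborhood $S$ of $0$, which we shrink freely. The stacks $\cX(C_t)$ form a bundle $\cX_S$ over $\cX(\PP^1)\times S$. It is associated to the action of the group scheme $J=G\bigl(\cO_S[z]/z(z-t)\bigr)$ on $\cG=J/G$. The space $\cG$ is the deformation of $G$ to its tangent space $\g$ at the identity, and it has an invariant relative volume form.

Call $\phi\in\cB^k_\lambda$ \textsl{liftable} if, for every $n$, it extends to a vector of $\cH^k_\lambda[t]/t^n$ killed by $\g+z(z-t)\g[z]$.

\begin{lemma}\label{liftable}
The liftable vectors form a subspace of dimension $\sum_\mu N_{\lambda\mu}^\mu$. For any set of marked points, a theta function on $\cX(C_0)$ extends to $\cX_S$ if and only if its components in Lemma~\ref{factor} are liftable.
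\end{lemma}
\begin{proof}
Let $\mathbb V$ be the graded $\C[t]$-module of coinvariants of $\cH^k_\lambda[t]$ under $\g+z^{-1}(z^{-1}-t)\g[z^{-1}]$. The space $\mathbb V/t\mathbb V$ is finite-dimensional, because the operators $z^{-1}e$ are locally nilpotent and the $e$ span $\g$. Hence $\mathbb V$ is finitely generated. Its rank is $\sum_\mu N_{\lambda\mu}^\mu$ by \cite{TUY}. The contravariant form identifies the extensions modulo $t^n$ with $\operatorname{Hom}(\mathbb V,\C[t]/t^n)$, and the first statement follows.

The proof of Lemma~\ref{factor} works over $\C[t]/t^n$, so a section which extends has liftable components. The sections which extend form the limit of the linear series on the generic fiber. By the first statement and Lemma~\ref{factor}, the two spaces have the same dimension.
\end{proof}

Thus we must show that every vector of $\cB^k_\lambda$ is liftable.

\subsection{The Chevalley generators}

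\textbf{From now on, $G$ is not of type $E_8$.} Our starting point is the following form of the genus one theorem of \cite{Wir} and \cite[\S4]{FM}.

\begin{proposition}\label{gens}
For $1\le i\le r$ there is a linear combination $\chi_i$ of the characters with highest weight in $P_{g_i}$, such that the lowest terms $p_i$ of the $\chi_i$ at the identity freely generate $\C[\g]^G$.
\end{proposition}
\begin{proof}
By Wirthm\"uller's theorem \cite{Wir}, the $W$-invariant weak Jacobi forms are freely generated over the modular forms by forms of weight $-d_i$ and index $g_i$. Here $d_0=0$ and $d_1,\dots,d_r$ are the degrees of $W$. Their Jacobian is a nonzero multiple of the Weyl--Kac denominator, normalized to have lowest term $\prod_{\alpha>0}\alpha$ \cite{Wa}.

Let $\chi_i$ be the $q^0$-term of the $i$th form. Quasi-periodicity gives the bound on its weights. There are no modular forms of negative weight, so the $i$th form vanishes to order $d_i$ at the origin, and its term $p_i$ of that degree is independent of $q$. Comparing lowest terms in the Jacobian shows that the $p_i$ are algebraically independent. Since they have the right degrees, they generate.
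\end{proof}

We put $p_0=\chi_0=1$, and let $p_1$ be the quadratic generator, so that $g_1=1$. The pairs $(d_i,g_i)$, $i\ge1$, which we need are these.
$$\begin{array}{c|l}
B_r&(2,1),(4,1),(6,2),\dots,(2r,2)\\
D_4&(2,1),(4,1),(4,1),(6,2)\\
F_4&(2,1),(6,2),(8,2),(12,3)\\
E_6&(2,1),(5,1),(6,2),(8,2),(9,2),(12,3)\\
E_7&(2,1),(6,2),(8,2),(10,2),(12,3),(14,3),(18,4)
\end{array}$$
The function $t^{-d_i}\chi_i$ is regular on $\cG$ and restricts to $p_i$ on $\g$. It is $G$-invariant and is killed by $(ze)^{g_i+1}$.

\section{An estimate at infinity on the Lie algebra}

\subsection{Statement of the estimate}

A divisorial valuation is \textsl{normalized} if it is the order of vanishing along a prime divisor $E$ on some model. For a rational top form $\Omega$, set $A_\Omega(\operatorname{ord}_E)=1+\operatorname{ord}_E\Omega$, and extend $A_\Omega$ by homogeneity. This is the order of $\Omega$ relative to the lattice of \textsl{logarithmic forms}, which is generated by the $df/f$. It is unchanged by finite extensions of the field. For a valuation $v$ of $\C(\g)$, define
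$$m(v)=\max_{i,I}\frac{-v(\partial^Ip_i)}{g_i},$$
where $\partial^I$ runs over all partial derivatives. If $v$ is normalized and has no center on $\g$, then $m(v)\ge1$.

\begin{theorem}\label{estimate}
There is an $\eta>0$ such that
$$A_{dx}(v)+(2h-\eta)m(v)>1$$
for every normalized divisorial valuation $v$ of $\C(\g)$ with no center on $\g$.
\end{theorem}

Choose a smooth compactification of $\g$ with normal crossing boundary on which $m$ is given by a $\Q$-divisor. We may take it equivariant under $G$, translations and dilations. It suffices to prove the inequality for its finitely many boundary components. So for the rest of this section $v$ is invariant under these three groups, and we must show that
$$A:=A_{dx}(v)+2h\,m(v)>1.$$

\subsection{Reduction to a Cartan subalgebra}

Call a valuation $w$ of $\C(\h)$ \textsl{admissible} if it is divisorial or trivial, and is invariant under translations and dilations. Write $n(f)=-w(f)$. For nonzero polynomials, $n(f)\ge0$. Let $\sO\subset\sK$ be the valuation ring and its fraction field, or any convenient extension of these. Lengths of $\sO$-modules are measured by $w$.

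Let $T\subset\h_\sK$ be the dual of the lattice of logarithmic forms. It contains $\h_\sO$. For a subspace $\Pi\subset\h$, the module $(T\cap\Pi_\sK)/\Pi_\sO$ is a sum of $\dim\Pi$ cyclic modules. We call their lengths the \textsl{elementary divisors} of $\Pi$, and denote their sum by $\beta(\Pi)$. Set
$$\beta=\beta(\h),\qquad b_\alpha=\beta(\C\alpha),\qquad b=\sum_{\alpha>0}b_\alpha,\qquad a=\sum_{\alpha>0}n(\alpha),$$
$$m=\max_i n(p_i)/g_i,\qquad \nu_i=g_im-n(p_i)\ge0,\qquad\delta=hm-a.$$
The form $\bigwedge_{i\ge1}dp_i/p_i$ is logarithmic, so $\beta\le\sum n(p_i)-a$. In other words,
\begin{equation}\label{nu}
\delta-\beta\ \ge\ \sum_{i=0}^r\nu_i\ \ge\ \nu_0=m.
\end{equation}

A \textsl{triangular list} is a sequence of disjoint pairs $\{\alpha_j,\alpha_j'\}$ of positive roots with the following property: $\gamma_j=\alpha_j+\alpha_j'$ is a root, and it is not the sum of any other two roots taken from the pairs of index at least $j$. Let $\Pi_j$ be the plane spanned by the $j$th pair.

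\begin{proposition}\label{cartan}
Extend $v$ along $G/H\times\h\to\g$, and let $w$ be the restriction of the extension to $\C(\h)$. Then $w$ is admissible and $m=m(v)$. For every choice of positive roots and every triangular list,
$$A\ge2\delta-\beta-b+\sum_j\bigl(b_{\alpha_j}+b_{\alpha_j'}+b_{\gamma_j}-\beta(\Pi_j)\bigr).$$
\end{proposition}
\begin{proof}
Both sides are homogeneous, so we may assume that the extension has value group $\Z$. It is invariant under $G$ and dilations, since these groups are connected. Let $U^-,U$ be the opposite maximal unipotent subgroups, and write the generic point of $\g$ as $x=\Ad(u^-u)y$ with $y\in\h$. The flag variety has no nontrivial invariant valuation, so $u^-$ is integral.

Let $\xi$ be a logarithmic form for $w$. Its pullback takes the value $(\Ad(u^-u)\xi,X)$ on a constant vector field $X\in\g$. Such vector fields are logarithmic for $v$. Therefore
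\begin{equation}\label{springer}
\Ad(u)\xi\text{ is integral for all }\xi\in T^*.
\end{equation}
In particular $\xi$ is integral. So derivatives do not increase $n$, and $w$ is admissible. The equality $m=m(v)$ follows from the translation invariance of $v$.

Complete both fields and pass to the algebraic closures of the residue fields. We obtain $\sK=\mathsf k((s))\subset\mathsf k'((s))$, where $\mathsf k'/\mathsf k$ has a transcendence basis $c_1,\dots,c_{2N}$. Let $F\subset U(\sO)\backslash U(\sK)$ be the locus defined by \eqref{springer}. We claim that
$$A\ge2\delta-\beta-\dim F.$$
Indeed, $dx=\prod_{\alpha>0}\alpha(y)^2\,du^-du\,dy$. Evaluate this on a basis of logarithmic derivations containing the $\partial/\partial c_j$. The determinant is block triangular, and gives $A_{dx}(v)\ge-2a-\beta-\ell$. Here $\ell$ is the length of the span of the $(\partial u/\partial c_j)u^{-1}$ modulo integral vectors. Now substitute $c_j+\sum_{l\ge1}c_{jl}s^l$ for $c_j$, with new indeterminates $c_{jl}$. This carries $u$ to another point of $F$, at which $\partial/\partial c_{jl}$ acts as $s^l\partial/\partial c_j$. Its field of definition therefore has transcendence degree at least $\ell$. Thus $\ell\le\dim F$, which proves the claim.

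To bound $\dim F$ we refine the argument of Kazhdan and Lusztig \cite{KL}. Write $u=\exp\sum u_\alpha e_\alpha$ with $u_\alpha\in s^{-1}\mathsf k[s^{-1}]$. Condition \eqref{springer} says that, for each positive root $\gamma$,
$$u_\gamma\gamma+\sum_{\alpha+\alpha'=\gamma}c_{\alpha\alpha'}u_\alpha u_{\alpha'}(\alpha'-\alpha)+(\text{terms of higher degree})\in T,$$
where the sum is over unordered pairs and $c_{\alpha\alpha'}\ne0$. By induction on height, $F$ is finite-dimensional. It is contracted to the origin by $\rho^\vee$, so it has the same dimension as its tangent cone there.

On the tangent cone, $u_\gamma$ has a pole of order at most $b_\gamma$, and the quadratic sum lies in $T+\sK\gamma$. Set $u_\alpha=0$ for the roots not in the list. This lowers the dimension by at most the sum of their $b_\alpha$. Next degenerate by the torus which gives weight $-3^{-j}$ to both roots of the $j$th pair. By triangularity, this pair gives the term of greatest weight in the equation for $\gamma_j$. The limit therefore satisfies
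$$u_{\alpha_j}u_{\alpha_j'}\alpha_j\in T+\sK\gamma_j.$$
So $u_{\alpha_j}u_{\alpha_j'}$ has a pole of order at most $\beta(\Pi_j)-b_{\gamma_j}$. This number is at least $b_{\alpha_j}$ and $b_{\alpha_j'}$. Hence it bounds the dimension of the set of pairs $(u_{\alpha_j},u_{\alpha_j'})$, whether or not one of them vanishes. Summing gives the proposition.
\end{proof}

\subsection{A compactification of the Cartan subalgebra}

Regard $p_0,\dots,p_r$ as homogeneous coordinates of weights $g_i$ on a compactification $\WP$ of $\h/W$. This is the space of \cite{FM} for the cuspidal cubic. Let $\ov\h$ be its normalization in $\C(\h)$. Let $\deg_\alpha$ denote the degree along lines parallel to $\alpha$. We say that a polynomial $f$ on $\h$ has \textsl{level} $k$ if $\deg_\alpha f\le2k$ for all long roots $\alpha$.

\begin{lemma}\label{boundary}
The components of $\ov\h-\h$ are the divisors $D_\alpha$ with valuation $-\deg_\alpha$, for $\alpha$ a long root. The sections of $\cO(k)$ on $\ov\h$ are the polynomials of level $k$.
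\end{lemma}
\begin{proof}
The function $\chi_i\circ\exp$ on $\h$ is killed by $\prod_{|j|\le g_i}(\partial_\alpha-j)$, so $\deg_\alpha p_i\le2g_i$. The Jacobian of the $p_i$ has degree $2h-3=\sum_{i\ge1}2g_i-1$ along $\alpha$. Hence equality holds for each $i$, and the leading coefficients are algebraically independent. Thus $-\deg_\alpha$ restricts to twice the order along $\{p_0=0\}$. The divisors over $\{p_0=0\}$ are conjugate under $W$, and both statements follow.
\end{proof}

Translations and dilations act on $\ov\h$ and preserve the center $Z\subset\ov\h$ of an admissible valuation. For $x\in\ov\h$, let $R_x=\{\alpha:x\in D_\alpha\}$. We use the following facts.
\begin{enumerate}
\item[(a)] If $\alpha\in R_x$ and $f$ has level $k$, the section $\partial_\alpha f$ of $\cO(k)$ vanishes at $x$.
\item[(b)] If $x\in Z$ and $\deg_\alpha f\le2k$ for all $\alpha\in R_x$, then $n(f)\le km$. Indeed, $f$ is a regular section near $x$, by normality.
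\item[(c)] If $x\in Z$ and $R_x$ lies in a subspace $\mathfrak s$, then $\beta(\Pi)=\beta(\Pi\cap\mathfrak s)$ for all $\Pi$. Indeed, by (b) the linear forms vanishing on $\mathfrak s$ are units, so $T\subset\h_\sO+\mathfrak s_\sK$.
\item[(d)] If $p_1(x)\ne0$, then $R_x$ contains at most one pair $\pm\alpha$. Indeed, the quadratic polynomials have level one, and their values at $x\in D_\alpha$ determine $\pm\alpha$.
\end{enumerate}
The \textsl{slope} of a homogeneous section of $\cO(k)$ is its degree divided by $k$. Put
$$\kappa=\min\{d_i/g_i:\nu_i=0\}.$$
Contract a general point of $Z$ by dilations. The limit is a fixed point $x\in Z$. Among the homogeneous sections which are nonzero on $Z$, exactly those of least slope are nonzero at $x$. One of them is a $p_i$, so this least slope is $\kappa$. If $\kappa>0$, then $x=\lim_{c\to\infty}cy_0$, where $p_i(y_0)=0$ for all $p_i$ of positive slope different from $\kappa$.

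Return to the valuation of Proposition~\ref{cartan}. The $n(p_i)$ are integers, and $n(p_1)\ge1$.

\begin{lemma}\label{easy}
If $\nu_1=0$ or $b\le\delta$, then $A>1$.
\end{lemma}
\begin{proof}
Use the empty list and \eqref{nu}. If $\nu_1=0$, then $b=\beta$ by (c) and (d), so $A\ge2m\ge2$. If $\nu_1>0$ and $b\le\delta$, then $A\ge\nu_0+\nu_1=n(p_1)+2\nu_1>1$.
\end{proof}

\subsection{The classical groups and $G_2$}\label{classical}

Let $x_j$ be the standard coordinates on $\h$. In types $A$ and $G_2$ there are $r+1$ of them, with sum zero. Let $m_0=\sum n(x_j)$. The product $\prod x_j$ has level one, so $m_0\le m$. In type $C$ its square has level one, so $2m_0\le m$.

The form $\xi=\sum dx_j/x_j$ is logarithmic. Hence $b_\alpha\le c_\alpha:=w(\xi(\alpha))$. For $\alpha=x_i\pm x_j$ we have
$$n(\alpha)+c_\alpha=n(x_i)+n(x_j),$$
and this also holds for $\alpha=2x_i$ with $j=i$. Summing gives $a+b\le rm_0$ in type $A$, $a+b\le2rm_0$ in type $C$, and $a+b\le(2r-2)m_0$ in type $D$. In type $G_2$, the long roots contribute at most $2m_0$. The short roots contribute $m_0$ to $a$, and each has $b_\alpha\le\min n(x_j)$. In all these cases $a+b\le hm$, and Lemma~\ref{easy} applies.

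In type $B_r$, $r\ge3$, the same computation gives $b\le\delta+\sum b_j$, where $b_j=b_{x_j}\le n(x_j)$. Thus
$$A\ge\Bigl(m-\sum b_j\Bigr)+\nu_1+\nu_2+\nu_3.$$
We may assume $\nu_1>0$. Since $2m\in\Z$ and $\nu_1\equiv\nu_2\equiv m\bmod\Z$, we have $\nu_1+\nu_2\ge1$. We are done unless $\sum b_j=m$, in which case $b_j=n(x_j)$ for all $j$. The quartic $f=2\sum x_j^4-(\sum x_j^2)^2$ has level one, so $0=n(\partial_j^4f)\le m-4b_j$. Hence $n(p_3)\le\frac32m$ and $\nu_3>0$. So $A>1$ again.

\subsection{The cases $F_4$, $E_6$ and $E_7$}

Here we need nonempty lists. For $E_7$, use the del Pezzo notation $(ij)=e_i-e_j$ and $[ijk]=\ell-e_i-e_j-e_k$. These roots have heights $j-i$ and $i+j+k-5$. Take the following $21$ pairs, read by rows.
$$\begin{array}{llll}
(12),(23)&(34),(45)&(56),(67)&[123],(25)\\
(13),[124]&(24),(46)&(35),(57)&\\
(14),[125]&(36),[134]&&\\
(15),[126]&(26),[234]&(37),[135]&\\
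(16),[127]&(27),[235]&[145],[236]&\\
(17),[146]&[137],[245]&&\\
{}[156],[237]&[147],[256]&&\\
{}[157],[346]&[247],[356]&&
\end{array}$$
For $E_6$, take the ten pairs in which the index $7$ does not occur. For $F_4$, give roots by their coefficients in Bourbaki's numbering, and take
$$\begin{array}{llll}
1000,0100&0010,0001&0110,0011&1100,0120\\
1110,0111&1111,0121&1120,0122&1220,1122.
\end{array}$$
Four of these pairs span an $A_2$ of long roots, and four span an $A_2$ of short roots.

These lists are triangular. The pairs are ordered by their smaller height. Roots of a given height are linearly independent, which settles the pairs of equal heights. In each other pair the lower root is the last of its height in the list, which settles those whose heights differ by one. Only $[123]+(25)=[135]$ remains, and it is not a sum of two roots of height two.

Averaging Proposition~\ref{cartan} over $W$ gives $A\ge2\delta-\beta-\Phi$, where
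$$\Phi=4\bar\beta_{\rm long}+4\bar\beta_{\rm short}\ \ (F_4),\qquad\Phi=\tfrac16b+10\bar\beta\ \ (E_6),\qquad\Phi=21\bar\beta\ \ (E_7).$$
Here $\bar\beta$ is the mean of $\beta(\Pi)$ over the planes spanned by subsystems $A_2$ of the indicated kind.

The next three lemmas concern arbitrary admissible valuations. Write $I_d$ for the generator of degree $d$. Say that $\kappa$ is \textsl{small} if $\kappa\le3$ for $F_4$, and if $\kappa\le4$ for $E_6$ and $E_7$.

\begin{lemma}\label{levi}
If $\kappa$ is small, there is an $x\in Z$ such that $R_x$ lies in a subsystem of type $A_2$, $D_5$ or $D_6$, for $G$ of type $F_4$, $E_6$ or $E_7$ respectively.
\end{lemma}
\begin{proof}
For $\kappa\le2$ this follows from (d). Let $\h'$ be the span of a subsystem $D_4$ of long roots. Let $f_1=x_1x_2x_3x_4$, and let $f_2,f_3$ be its transforms under triality, normalized so that $\sum f_j=0$. By the table, an invariant of $D_4$ has slope at most $4$, with equality only for forms in the $f_j$. So the $p_i$ of slope greater than $4$ vanish on $\h'$, and $(I_2,I_6,I_8,I_{12})$ maps $\h'$ finitely onto $\C^4$. Moreover $I_8$ and $I_{12}$ restrict to binary forms in the $f_j$ with no common zero. Thus we may assume $y_0\in\h'$.

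If $\kappa=3$, take $y_0=(1,\omega,\omega^2,0)$ with $\omega$ a primitive cube root of unity. The common kernel of the $df_j(y_0)$ is the $A_2$-plane $x_4=x_1+x_2+x_3=0$. By (a), this settles $F_4$. For $E_6$ and $E_7$, translate $x$ in the $x_4$-direction and let the translation tend to infinity. Since $\partial_4f_1(y_0)\ne0$, we reach a fixed point of $Z$ at which $I_8$ or $I_{12}$ is nonzero. So for $\kappa=3$ or $4$ we may take $x=\lim cy_0$, where $y_0\in\h'$ and at most one $f_j(y_0)$ is zero.

For $E_6$, the normal derivatives of $I_5$ along $\h'$ span a space of invariant quartics of level one. This space is stable under triality, and it is nonzero because $\h'$ contains regular elements. It therefore contains the $f_j$, and $dI_5(y_0)\ne0$. By (a), $R_x$ lies in a hyperplane containing $\h'$, and hence in a $D_5$.

For $E_7$, the roots orthogonal to $\h'$ are $\pm\theta_1,\pm\theta_2,\pm\theta_3$. A root other than $\pm\theta_j$ which is not orthogonal to $\theta_j$ restricts on $\h'$ to a factor of some $f_l$ with $l\ne j$. So for some $\theta=\theta_j$, the reflection $s_\theta$ generates a direct factor of the stabilizer of $y_0$. Then $\theta^2$ is one of the analytic coordinates on $\h/W$ at $y_0$. It vanishes on the image of $\h'$, which is the smooth germ $I_{10}=I_{14}=I_{18}=0$. It follows that $\partial_\theta^2I_d(y_0)\ne0$ for $d=10$, $14$ or $18$. This section has slope $4$, so it is nonzero at $x$. By (a), $\theta$ is not in the span of $R_x$. Since $s_\theta$ preserves $R_x$, we get $R_x\subset\theta^\perp$, which is of type $D_6$.
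\end{proof}

\begin{lemma}\label{base}
If $\kappa$ is small, then $b\le\delta$, $\beta\le\frac12\delta$ and $\Phi\le\frac{31}{30}\delta$.
\end{lemma}
\begin{proof}
Let $M$ be the system $D_5$ or $D_6$ of Lemma~\ref{levi}, or the long roots $D_4$ for $F_4$. Let $h_M$ be its Coxeter number. Use the notation of \S\ref{classical} for $M$, and put $c_\alpha=0$ for $\alpha\notin M$. By (c), $b_\alpha=0$ for these roots. By (b), $m_0\le m$, and the positive roots outside $M$ contribute at most $(h-h_M)m$ to $a$. Hence $b\le\sum_{\alpha>0}c_\alpha\le\delta$. The forms $dx_j/x_j$ show that $\beta\le m_0$, and $m_0\le\delta-\beta$ by \eqref{nu}.

Let $\Pi$ be an $A_2$-plane. We claim that $\beta(\Pi)\le\sum_{\alpha\in\Pi,\,\alpha>0}c_\alpha$, with the exceptions noted below. Suppose first that the roots of $\Pi$ lie in $M$. After sign changes, they are the differences of three coordinates. The determinant on $\Pi$ of the logarithmic forms $\sum dx_j/x_j$ and $\sum dx_j/x_j^2$ is a Vandermonde determinant in the $1/x_j$, and this gives the claim.

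Otherwise we use (c). For $F_4$, a short plane meets a long plane in $0$. For $E_6$, the plane $\Pi$ meets the span of $M$ in a root line. The same holds for $E_7$, except for the $16$ of the $336$ planes which contain $\theta$. These meet $\theta^\perp$ in a line $\C(\pm1,\dots,\pm1)$, so $\beta(\Pi)\le\min n(x_j)$. This is at most each of the thirty $c_\alpha$, and hence at most $\delta/30$. Averaging gives $\Phi\le\delta$ for $F_4$ and $E_6$, and $\Phi\le\delta+\delta/30$ for $E_7$.
\end{proof}

\begin{lemma}\label{middle}
If $G$ is of type $E_7$ and $\kappa=14/3$ or $9/2$, then $b\le\delta$.
\end{lemma}
\begin{proof}
Let $d=14$ or $18$ respectively, and adjoin $\zeta$ with $\zeta^3=I_{14}$ or $\zeta^4=I_{18}$. The remaining $p_i/\zeta^{g_i}$ are coordinates on an orbifold chart of $\WP$, and the center of $w$ contains its origin. Put
$$\xi=d(I_{10}/\zeta^2)\quad\text{or}\quad\xi=d(I_{10}/\zeta^2+I_{14}/\zeta^3),\qquad Q=\zeta^{18}\prod_{\alpha>0}\frac{\xi(\alpha)}{\alpha}.$$
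The function $Q$ is $W$-invariant and has no poles along the mirrors. Near $D_\theta$, let $y$ be the coordinate in the direction $\theta$. Then $\zeta$ grows like $y^2$ and $\prod\alpha$ like $y^{33}$. All $\xi(\alpha)$ are bounded, and $\xi(\theta)=O(y^{-3})$ because $\xi$ is the differential of a regular function even in $y$. Hence $Q$ is regular on the chart.

We compute $Q(0)$ along $cy_0$, $c\to\infty$. By Springer's theory \cite{Sp}, $y_0$ is a regular eigenvector of an element of $W$ of order $d$. The $dp_i(y_0)$ are a basis of eigenvectors, corresponding to the exponents $d_i-1$, which are distinct modulo $d$. Now $9$ is prime to $14$, and $13$ is prime to $18$. So the line of $dI_{10}(y_0)$, respectively $dI_{14}(y_0)$, is Galois conjugate to that of $y_0$, and is regular.

In the first case $Q$ grows like $c^{84-21-63}=1$. In the second it grows like $c^{81-j/2-63}$, where $j\le36$ is the number of positive roots orthogonal to $dI_{10}(y_0)\ne0$. In both cases $Q(0)\ne0$. Thus $w(Q)=0$, and $b\le\sum w(\xi(\alpha))=18m-a$.
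\end{proof}

We reduce to these lemmas by shrinking $w$. For rational $\sigma\ge0$, consider the map $(y,c,y')\mapsto cy+y'$ from $\h\times\C^*\times\h$ to $\h$. Give the source the monomial extension of $w$ in which $c$ has value $\sigma$ and the coordinates of $y'$ have value $0$. Its restriction $w_\sigma$ is admissible, $w_0=w$, and $(w_\sigma)_{\sigma'}=w_{\sigma+\sigma'}$. For homogeneous $f$,
$$n_\sigma(f)=\max_I\bigl(n(\partial^If)-\sigma\deg\partial^If\bigr).$$
So $m$ is a convex piecewise linear function of $\sigma$ with right derivative $-\kappa$, and $\kappa$ is eventually zero. Each $n(\alpha)$ falls at rate at most one. Since logarithmic forms pull back to logarithmic forms, the lattice for $w_\sigma$ contains $cT$. Therefore, on an interval where $\kappa$ is constant:
\begin{quote}
$\delta$ falls at rate at least $h\kappa-N$, and every elementary divisor falls at rate at most one.
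\end{quote}

By Lemmas~\ref{easy}, \ref{base} and \ref{middle}, only the following three cases remain.

\medskip\noindent\textbf{$F_4$ with $\kappa=4$.} Let $\Theta=\frac32\delta-\frac12\beta-\Phi$. While $\kappa=4$, it falls at rate at least $18-2-16=0$. Once $\kappa$ is small, $\Theta\ge0$ by Lemma~\ref{base}. So $\Theta(w)\ge0$, and
$$2A\ge\delta-\beta\ge1+2\nu_1+\nu_2.$$
Here $\nu_1$ and $\nu_2$ are positive, $\nu_1\in\frac12\Z\cup\frac13\Z$, and $\nu_2\equiv2\nu_1\bmod\Z$. Hence $A>1$.

\medskip\noindent\textbf{$E_6$ with $\kappa\ge9/2$.} Let $\Theta=\frac74\delta-\frac34\beta-\Phi$. While $\kappa\ge9/2$, it falls at rate at least $\frac74\cdot18-\frac92-26>0$. As before $\Theta(w)\ge0$, so $4A\ge\sum\nu_i$. Now $2m\in\Z$, and the $\nu_i$ belonging to the degrees $0,2,6,8,12$ are positive. They are therefore at least $\frac32,\frac12,1,1,\frac12$, and $A>1$.

\medskip\noindent\textbf{$E_7$ with $\kappa=5$.} Use the same $\Theta$. The bounds on the $\nu_i$ are unchanged, so it suffices to prove $\Theta(w)\ge0$. While $\kappa=5$, $\Theta$ falls at rate at least $\frac74\cdot27-\frac{21}4-42=0$. We may thus pass to the first $\sigma$ with $\kappa<5$, where $b\le\delta$.

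Let $\bar\varepsilon$ be the mean of the larger elementary divisor of an $A_2$-plane. The smaller one is at most $b_\alpha$ for each root $\alpha$ of the plane. Hence $\Phi\le21\bar\varepsilon+b/3$, and at this value of $\sigma$,
$$\Theta\ge\Theta':=\tfrac{17}{12}\delta-\tfrac34\beta-21\bar\varepsilon.$$
While $\kappa=14/3$, $\Theta'$ falls at rate at least $\frac{17}{12}\cdot21-\frac{21}4-21>0$. When $\kappa=9/2$ we have $dI_{10}(y_0)\ne0$. By (a) and (c), at most six elementary divisors of $\h$ are then nonzero. So $\Theta'$ falls at rate at least $\frac{17}{12}\cdot18-\frac92-21=0$. Once $\kappa$ is small, Lemma~\ref{base} gives
$$\Theta'\ge\bigl(\tfrac{17}{12}-\tfrac38-\tfrac{31}{30}\bigr)\delta=\tfrac1{120}\delta\ge0.$$
This completes the proof of Theorem~\ref{estimate}.\qed

\section{Positivity over moduli of parabolic bundles}

\subsection{Many marked points}\label{many}

Let $\widetilde C$ be smooth and projective, possibly disconnected, and let $\Sigma\subset\widetilde C$ be finite. Mark $q$ further points on each component. Give them weights $\tau_j$ from a fixed finite set of rational points of the open alcove, and let $\cA$ be the $\Q$-line bundle $\cL(1,\vec\tau)$. We write line bundles additively. Recall that $-K_{\cX(\widetilde C)}=\cL(2h,2\rho,\dots,2\rho)$.

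We use the following standard facts \cite{TW,BS,Ku}. The points of $\cX(\widetilde C)$ are $G$-bundles on an orbifold curve $\mathfrak C$, with isotropy $\exp(2\pi i\tau_j)$. The semistable ones have semistable adjoint bundles, satisfy semistable reduction, and have a projective moduli space on which $\cA$ is ample. A small generic change of the weights defines an open substack $\cM$ of the semistable locus. It is a smooth proper Deligne--Mumford stack with projective coarse space.

Let $\cF$ be a subbundle or quotient of an adjoint bundle on a component of $\mathfrak C$, with no isotropy invariants at the marked points. Orbifold Riemann--Roch gives a constant $c>0$ such that, for $q\gg0$,
\begin{equation}\label{RR}
-\chi(\cF)\ge cq\operatorname{rk}\cF-\deg\cF.
\end{equation}
The isotropy invariants in $\g$ form a Cartan subalgebra. So \eqref{RR} applies to $\g/\mathfrak p$ for a parabolic reduction, to the nontrivial eigenbundles of an automorphism, and to subbundles consisting of nilpotent elements.

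Let $\cM^0$ be the locus of stable bundles whose automorphisms are central. By \eqref{RR}, its complement in $\cX(\widetilde C)$ has codimension at least $cq$. In particular $\cA$ is semiample and big on $\cM$. Also, a noncentral automorphism acts on the tangent space of $\cM$ with age at least $cq/2$, since its eigenvalues on $\g$ come in inverse pairs.

We write $A_\cM(v)$ for the log discrepancy of the restriction of a valuation $v$ to $\C(\cM)$. It is zero if the restriction is trivial.

\subsection{Hecke modifications}

Fix a product $\Gamma$ of spherical Schubert varieties in the affine Grassmannians at the points of $\Sigma$. The corresponding Hecke modifications form a $\Gamma$-bundle over $\cX(\widetilde C)$. If $Q$ is a modification of $P$, then $\cA_Q-\cA_P$ is the fiber of $\cO_\Gamma(1)$. For $cq>\dim\Gamma$, every modification of the generic bundle is semistable.

Fix $k_1$ such that the sections of $k_1\cA$ have no common zero on the semistable locus. They extend to the whole stack. For a bundle $Q$ over a valuation ring, let $o(Q)$ be their least order of vanishing, divided by $k_1$.

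\begin{lemma}\label{hecke}
Given $\epsilon>0$, the following holds for $q\gg0$. Let $v$ be a divisorial valuation of a finite extension of $\C(\cM)$, with ring $\sO$, such that the generic bundle extends to $P\in\cM(\sO)$. Then every modification $Q$ of $P$ over $\sO$ satisfies $o(Q)\le\epsilon A_\cM(v)$.
\end{lemma}
\begin{proof}
After a finite extension, the generic fiber of $Q$ has a semistable model $Q'$. By properness of the Hecke correspondence, $Q'$ is a modification of a model $P'$ of the generic fiber of $P$. Normalize $v$ by $v(s)=1$ for a uniformizer $s$. Let $d$ be the least integer with $s^d\ad P\subset\ad P'$. By duality, $s^d\ad P'\subset\ad P$. Below, $C_1$ and $C_2$ are constants depending only on $\Gamma$.

Since $o(P)=o(Q')=0$, the number $o(Q)+o(P')$ is the relative index of the two lattices $\cA_Q-\cA_P$ and $\cA_{Q'}-\cA_{P'}$. Now $\cO_\Gamma(-1)$ is a subbundle of a fixed finite-dimensional representation of the adjoint jet groups at $\Sigma$. The transition from $P$ to $P'$ acts on this representation with poles bounded by a multiple of $d$. Hence $o(Q)\le C_1d$.

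Let $\mathcal E$ be the double dual of $\ad P+\ad P'$, and let $\mathcal Q=\mathcal E/\ad P'$. At a generic point of the special fiber, the Cartan decomposition lets us take the transition to be $s^\mu$ for a coweight $\mu$. Filter $\mathcal Q$ by the kernels of the powers of $s$. There are $d$ nonzero graded pieces, and they are subsheaves of $\ad P'_0$ consisting of nilpotent elements. Their slopes are at most $C_2$, since $P'_0$ is a bounded modification of a semistable bundle. By \eqref{RR},
$$\operatorname{length}H^1(\mathcal Q)\ge d(cq-C_2).$$

The map $\ad P\to\mathcal Q$ has finite cokernel, so $H^1(\ad P)\to H^1(\mathcal Q)$ is surjective. Let $\partial$ be a logarithmic derivation of $\sO$. Since $\partial(s^\mu)s^{-\mu}$ is integral, local lifts of $\partial$ to $P$ and to $P'$ differ by sections of $\mathcal E$. Thus the Kodaira--Spencer class of $\partial$ in $H^1(\ad P)$ maps to zero in $H^1(\mathcal Q)$. These classes span a submodule of colength $A_\cM(v)$. Hence $A_\cM(v)\ge d(cq-C_2)$, and the lemma follows.
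\end{proof}

\subsection{Linear systems with small base loci}

\begin{proposition}\label{positive}
Let $V$ be a finite-dimensional $\prod_\Sigma G[[z]]$-submodule of a sum of copies of $\bigl(\bigotimes_\Sigma\cH^{k_0}_0\bigr)^{\otimes l}$. Let $\PP\to\cM$ be the associated bundle of projective spaces of lines, and let $\epsilon>0$. For $q\gg0$ there are an $n>0$ and a linear system
$$\Lambda\subset\bigl|n\bigl(\cO_\PP(1)+l(k_0+2h)\cA\bigr)\bigr|$$
such that $v(\Lambda)\le n\epsilon A_\cM(v)$. This holds for every divisorial valuation $v$ of every integral stack which maps to $\PP$ and dominates $\cM$.
\end{proposition}
\begin{proof}
Choose $\Gamma$ so that $V$ lies in a sum of copies of $D^{\otimes l}$, where $D=H^0(\Gamma;\cO(k_0))^*$ is the Demazure module. Let $B\to\cM$ be generically finite, with $B$ a smooth projective variety. Let $\Gamma_B\to B$ be the bundle of modifications.

Blow up the pullback to $\Gamma_B$ of the base ideal of $k_1\cA$. By flattening, after modifying $B$ we may assume that the normalized blow-up is equidimensional over $B$. We may also assume that its exceptional divisor $E$ lies over a normal crossing divisor $\sum B_i$. Let $\Delta=\sum a_iB_i$ be the least divisor whose pullback is at least $E/k_1$. Apply Lemma~\ref{hecke}, with a small $\epsilon'$, to arcs through general points of the components of $E$. We get $a_i\le\epsilon'A_\cM(B_i)$. Since $\sum B_i$ has normal crossings, $v(\Delta)\le\epsilon'A_\cM(v)$ for all $v$.

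We now use Viehweg's fiber product trick \cite{Vi}. The variety $\Gamma$ is Gorenstein with rational singularities, and $K_\Gamma=\cO(-h)$ \cite[\S2]{BK}. Let $\pi\colon\Gamma_B^n\to B$ be the $n$th fiber power, with $n$ sufficiently divisible. Put $L=(k_0+h)\sum_{j=1}^n(\cO_j(1)+\cA)$. Then
$$\pi_*(K_{\Gamma_B^n}+L)=(D^*)^{\otimes n}\otimes\bigl(K_B+n(k_0+h)\cA\bigr).$$
The theta functions of the $n$ modified bundles define a $\Q$-linear system in $L$. Its multiplier ideal $\mathcal J$ contains $\pi^*\cO(-n(k_0+h)\Delta)$. By Koll\'ar's vanishing theorem \cite[Ch.~10]{Ko}, ample twists of $\pi_*\bigl((K_{\Gamma_B^n}+L)\otimes\mathcal J\bigr)$ have no higher cohomology. By Castelnuovo--Mumford regularity, this sheaf becomes globally generated after a twist independent of $n$.

Replace $n$ by $ln$ and restrict to $\PP\times_\cM B$. Since $\cA$ is semiample and big, the extra $lnh\cA$ absorbs $K_B$ and the twist, at the cost of a fixed effective divisor $\Delta_0$. We obtain sections of the required line bundle whose base ideal contains $\cO(-ln(k_0+h)\Delta-\Delta_0)$. As $v(\Delta_0)$ is at most a constant times $A_\cM(v)$, they satisfy the inequality for large $n$.

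Finally, take the coefficients of their characteristic polynomials over $\C(\PP)$. For each section $\sigma$ and each $v$, some coefficient $e_i$ has $v(e_i)\le i\,v(\sigma)$. Suitable powers of the coefficients span $\Lambda$.
\end{proof}

\section{Finite generation}

\subsection{Anticanonical linear systems}

Let $C$ be a curve, and let $\Sigma\subset\widetilde C$ be the preimage of its singular points. Take all $\tau_j=\rho/h$, so that $-K_{\cX(C)}=2h\cA$. Let $X$ be the coarse space of the part of $\cX(C)$ over $\cM^0$. It is a smooth quasi-projective variety. If the center of $G$ acts trivially on a line bundle, then its sections over $X$ and over $\cX(C)$ agree.

For a linear system $\Lambda\subset|-nK_X|$, let $A_\Lambda(v)$ be the log discrepancy of $(X,\frac1n\Lambda)$. It is computed from the pluricanonical forms $1/\sigma$, $\sigma\in\Lambda$, so it is defined even if $v$ has no center on $X$.

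Call a polynomial $f$ on $\g$ \textsl{bounded} at level $k$ if $v(f)\ge-k\,m(v)$ for all $v$. A theta function of level $k$ on $\cX(C_0)$ is bounded if its restrictions to the fibers $\g$ are. Equivalently, each of its components $\phi\in\cB^k_\lambda$ is bounded, in the sense that all coordinates of $x\mapsto\exp(zx)\phi$ are bounded polynomials.

\begin{proposition}\label{anti}
For $q\gg0$ there is a $\Lambda\subset|-nK_X|$, defining a generically finite map, such that $A_\Lambda(v)>0$ for all divisorial $v$. For $C=C_0$, we can choose $\Lambda$ to consist of bounded sections and to satisfy $A_\Lambda(v)>1$ for every normalized $v$ which is not a prime divisor of $X$.
\end{proposition}
\begin{proof}
Take $k_0$ large and $l$ sufficiently divisible, and let $k=lk_0$. On each factor $\g$ of the fiber, take the span of the derivatives of the $p_i^{k/g_i}$. On each factor $G$, take the matrix coefficients of the representations whose highest weights are $0$ and the $k\varpi_i/g_i$, where the $\varpi_i$ are the fundamental weights. The dual $V$ of the tensor product of these spaces satisfies the hypothesis of Proposition~\ref{positive}. For cusps this is Lemma~\ref{vacuum}. For nodes it follows from the PRV theorem \cite{Ma}: if $\mu\in P_k$ is $k_0$ times an element of the coroot lattice, then $\cH^k_\mu\subset(\cH^{k_0}_0)^{\otimes l}$.

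Choose smooth equivariant compactifications of the factors, with normal crossing boundary, on which these linear systems are free. Let $\ov X\to\cM$ be the associated bundle, and $\Omega$ the invariant volume form on the fiber. Write the polar divisor of the product system as $D=k\sum m(E)E$. On a factor $\g$, this $m$ is that of Section 2. On a factor $G$, a boundary divisor corresponds to a dominant cocharacter $\mu\ne0$, and
$$m(E)=\max_i\langle\varpi_i,\mu\rangle/g_i\ge1,\qquad A_\Omega(E)=-\langle2\rho,\mu\rangle\ge-(2h-2)m(E).$$
By this and Theorem~\ref{estimate}, for large $k_0$ we have
$$a_E:=A_\Omega(E)+\frac{2hk_0}{k_0+2h}\,m(E)>1\qquad\text{for all }E.$$
Moreover,
$$-K_{\ov X}=\frac{2h}{l(k_0+2h)}\bigl(D+l(k_0+2h)\cA\bigr)+\sum_E(1-a_E)E.$$
For small $\epsilon$, the system of Proposition~\ref{positive} therefore satisfies
$$A_\Lambda(v)\ge A_{\ov X}(v)+\sum_E(a_E-1)v(E)-\tfrac14A_\cM(v)\ge\tfrac34A_{\ov X}(v),$$
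and $A_\Lambda(E)=a_E$.

Suppose $C=C_0$. By the bound on ages in \S\ref{many}, $A_{\ov X}(v)\ge2$ for every normalized $v$ which is not a divisor of $\ov X$. Also, the sections in $\Lambda$ are bounded, with the factor $k_0/(k_0+2h)<1$ to spare.

Finally, let $D'$ be a relatively ample divisor supported on the boundary. Then $D'+a\cA$ is big for $a\gg0$. Multiply a high power of $\Lambda$ by a fixed birational system in a multiple of this class. The new system is generically finite. The change in $A_\Lambda$ is at most an arbitrarily small multiple of $A_{\ov X}$, and boundedness is preserved.
\end{proof}

\subsection{A model of Fano type}

\begin{lemma}\label{fano}
Let $S$ be a point or a smooth affine curve. Let $X'$ be smooth and projective over $S$, with an open subset $X$ such that $\cO(X)=\cO(S)$. Suppose that $K_{X'}+B+M\sim_\Q0$, where $M$ is semiample and big. Suppose that $B$ has normal crossing support and coefficients less than one, and is effective on $X$. Then there is a birational contraction $X'\dashrightarrow Z$, with $Z$ $\Q$-factorial and of Fano type over $S$, which contracts exactly the negative components of $B$.
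\end{lemma}
\begin{proof}
Write $B=B^+-B^-$ and take $M$ general in its class. The pair $(X',B^++M)$ is klt with big boundary, so it has a good minimal model $Z$ \cite{BCHM}. Its log canonical class is $B^-$, and all multiples of $B^-$ have only the sections $\cO(S)$. Hence exactly $B^-$ is contracted. Then $K_Z+B^+_Z+M_Z\sim_\Q0$ is klt with big boundary, so $Z$ is of Fano type.
\end{proof}

Let $\cR(C)=\bigoplus_kH^0(\cX(C);\cL(k))$, with all weights zero. This ring does not depend on the marked points.

\begin{corollary}\label{fg}
For every curve $C$, the ring $\cR(C)$ is a finitely generated normal domain with rational singularities.
\end{corollary}
\begin{proof}
By Lemma~\ref{factor} at level zero, $\cO(X)=\C$. Resolve the system of Proposition~\ref{anti} on a compactification of $X$. After removing a subset of codimension two from $X$, we may apply Lemma~\ref{fano}. The Cox ring of $Z$ is finitely generated \cite{BCHM} and log terminal \cite{GOST}. Invert in it the equations of the divisors of $Z$ which do not meet $X$. Then $\cR(C)$ is the ring of invariants of a diagonalizable group acting on this localization. The result follows from the theorems of Hilbert and Boutot.
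\end{proof}

\section{Lifting theta functions from the cusp}

\subsection{Bounded vectors}

\begin{proposition}\label{bounded}
Every bounded vector $\phi\in\cB^k_\lambda$ is liftable.
\end{proposition}
\begin{proof}
Work on $\PP^1$ with $\Sigma=\{0\}$. Take $\tau_1=(\lambda+2\rho)/(k+2h)$ and $\tau_j=2\rho/(k+2h)$ for $j>1$. Then
$$L:=\cL(k,\lambda,0,\dots,0)=K_\cM+(k+2h)\cA,$$
and $\phi$ is a bounded section of $L$ on $\cX(C_0)$. With $\eta$ as in Theorem~\ref{estimate}, choose a large and divisible $k_0$ and a rational $c>0$ such that
$$ck_0>k+2h-\eta,\qquad c(k_0+2h)<k+2h.$$
Let $\mathcal V\subset\cO(\cG)$ be the $J$-submodule generated by the $(t^{-d_i}\chi_i)^{k_0/g_i}$, $0\le i\le r$. By Lemma~\ref{vacuum}, Proposition~\ref{positive} applies to $(\mathcal V/t\mathcal V)^*$. Fix $q$ so that it holds with $c\epsilon<1$.

Choose a $J$-equivariant compactification $\ov\cG$, projective over $S$, with smooth total space. We require that its boundary and special fiber have normal crossings, that $\mathcal V$ generate a line bundle $\cO(D)$, and that the boundary support an effective ample divisor. Let $\ov X\to\cM\times S$ be the associated bundle. Write its special fiber as $F=\sum n_iF_i$, where $F_0$ contains the bundles on $C_0$ and $n_0=1$.

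Let $\Xi=cD+D'$, where $D'$ is a small general relatively ample $\Q$-divisor with positive coefficients on the boundary. For $0\le a\le1$, put
$$\cF_a=K_{\ov X}+(k+2h)\cA+\lceil\Xi-aF\rceil.$$
These line bundles decrease from $\cF_0$ to $\cF_1=t\cF_0$, one component $F_i$ at a time. By adjunction, each successive quotient is a line bundle on some $F_i$ of class
$$K_{F_i}+\Delta+c\bigl(D+(k_0+2h)\cA\bigr)+D'+c'\cA,\qquad c'>0.$$
Here $\Delta$ is a fractional boundary with relative normal crossings over $\cM$.

The component $F_i$ maps to the projective bundle of Proposition~\ref{positive}, with $\cO(1)$ pulling back to $D$. Log discrepancies of $(F_i,\Delta)$ are positive and at least $A_\cM$. So the third term can be represented by an effective divisor which keeps the pair klt. Since $\cA$ is nef and big and $D'$ is small, $D'+c'\cA$ is the sum of an ample class and a small effective divisor from $\cM$. By Kawamata--Viehweg vanishing, each quotient has $H^1=0$. Therefore $H^1(\cF_0/t\cF_0)=0$, and Nakayama's lemma gives $H^1(\cF_1)=0$ near $t=0$.

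It follows that every section of $(\cF_1+F_0)|F_0$ lifts to $\cF_1+F_0$. Off the boundary, this line bundle is $L$. On $F_0$ it is $L+\dv(dx)+\lceil\Xi\rceil$. By Theorem~\ref{estimate}, the pole allowed along a boundary divisor $E$ of $F_0$ is at least
$$A_{dx}(E)-1+ck_0\,m(E)>k\,m(E).$$
So the bounded section $\phi$ lifts. The lift extends to all of $\cX_S$ by the codimension bound of \S\ref{many}. Now apply Lemma~\ref{liftable}.
\end{proof}

\subsection{The Verlinde formula}

\begin{theorem}\label{main}
If $G$ is not of type $E_8$, every vector of $\cB^k_\lambda$ is liftable. Consequently, on every curve with nodes and cusps, $h^0(\cX(C);\cL(k,\vec\lambda))$ is given by the Verlinde formula for all $k$ and all $\lambda_j\in P_k$.
\end{theorem}
\begin{proof}
Take weights $\rho/h$ at $q\gg0$ points. Let $X\to S$ be the coarse space of the part of $\cX_S$ over $\cM^0$, so that $\cO(X)=\cO(S)$. Let $\Lambda_0$ be the system on $X_0$ given by Proposition~\ref{anti}. By Proposition~\ref{bounded} and Lemma~\ref{liftable}, it lifts to a system $\Lambda$ on $X$.

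Resolve $\Lambda$ on a compactification $X'$, whose special fiber $F$ has main component $F_0$. We obtain $K_{X'}+B+M\sim_\Q0$, where $M$ is semiample and big, and $B$ is effective on $X$ and does not contain $F_0$. Put $B'=B+F-F_0$. By adjunction, the coefficients of $B'|F_0$ are the numbers $1-A_{\Lambda_0}(E)<1$.

We first show that \emph{all} coefficients of $B'$ are less than one. Write $\lceil-B'\rceil=P-Q$, with $P$ and $Q$ effective and without common components. Then $P$ misses $X$, and $Q$ misses $F_0$. By Kawamata--Viehweg vanishing, $H^1(P-Q-F_0)=0$. So some element of $H^0(P)=\cO(S)$ equals $1$ on $F_0$ and $0$ on $Q$. Thus $Q=0$ after shrinking $S$.

Next we lift the anticanonical sections. The components of $F$ other than $F_0$ have negative coefficient in $B$. Apply Lemma~\ref{fano}, and then run a $(-K)$-minimal model program. We obtain $Z\to S$ with $-K_Z$ nef and big, whose anticanonical sections are regular on $X$, and whose special fiber $Z_0$ is birational to $X_0$. The pair $(Z,Z_0+B_Z+M_Z)$ is crepant to $(X',F_0+B'+M)$. It is therefore purely log terminal, and $Z_0$ is normal.

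The different on $Z_0$ is effective. Hence every prime divisor $E$ of $Z_0$ has $A_{\Lambda_0}(E)\le1$. By Proposition~\ref{anti}, $E$ is a prime divisor of $X_0$. It follows that
$$H^0(X_0;-nK_{X_0})\subset H^0(Z_0;-nK_{Z_0}).$$
When $nK_Z$ is Cartier, $H^1(Z;-nK_Z)=0$. So for these $n$, every section of $-nK_{X_0}$ extends to $X$.

Now fix $k>0$ and $\lambda\in P_k$. We may assume that $\lambda$ is in the root lattice, since otherwise $\cB^k_\lambda=0$. For $q\gg0$, every element of the compact form of $G$ is a product of $q$ conjugates of $\exp(2\pi i\rho/h)$. By \cite{TW}, the genus zero moduli space with weights $\lambda^*/k,\rho/h,\dots,\rho/h$ is then nonempty, so it has nonzero theta functions at all sufficiently divisible levels. Hence, for some $n$, the space $\cB^{nk}_{n\lambda}$ occurs in the decomposition of one of the spaces just extended. By Lemma~\ref{liftable}, all its vectors are liftable.

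It remains to extract an $n$th root. Let $\phi$ be a nonzero section of $L=\cL(k,\lambda,0,\dots,0)$ on $X_0$. We have shown that $\phi^n$ extends to a section $\sigma$ of $nL$ on $X$. Extend $L$ to $X'$, put $\Delta=\frac1n\dv\sigma$, and blow up further so that everything has normal crossings. Then
$$L-\lfloor B'+\Delta\rfloor-F_0\sim_\Q K_{X'}+M+\{B'+\Delta\},$$
so this line bundle has $H^1=0$. Since $\dv\phi=\Delta|F_0$ and the coefficients of $B'$ are less than one, $\phi$ is a section of $(L-\lfloor B'+\Delta\rfloor)|F_0$. It therefore lifts. The lift is regular on $X$, because $B'+\Delta$ is effective there. This proves \eqref{goal}, and with it the theorem.
\end{proof}

\section{Moduli spaces and semistability}

\subsection{The relative moduli space}

Let $\mathcal C\to B$ be a flat family of pointed curves over a scheme of finite type. The construction of \cite{TUY} gives coherent sheaves of coinvariants $\mathbb V_{k,\vec\lambda}$ on $B$, compatible with base change. The dual of the fiber at $b$ is $H^0(\cX(\mathcal C_b);\cL(k,\vec\lambda))$. This is stated in \cite{BF} for stable curves. The singularities enter its proof only through uniformization and the integrality of the group of maps from an affine curve to $G$, and both are proved there for all reduced curves.

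\begin{theorem}\label{moduli}
Suppose that $G$ is not of type $E_8$. The sheaves $\mathbb V_{k,\vec\lambda}$ are locally free. The algebra $\cR=\bigoplus_k\mathbb V_k^*$ is finitely generated over $\cO_B$ and commutes with base change. Thus $\Proj\cR\to B$ is flat and projective. Its fibers $\Proj\cR(\mathcal C_b)$ are irreducible and normal, with rational singularities. Over a smooth curve, the fiber is the moduli space of semistable $G$-bundles.
\end{theorem}
\begin{proof}
The stack of pointed curves with nodes and cusps is smooth. By Theorem~\ref{main}, the coinvariants have locally constant fiber dimension on it, so they are locally free. The statements about the fibers follow from Corollary~\ref{fg} and the theory for smooth curves.

For finite generation, it suffices by Nakayama's lemma to bound the degrees of generators of the fibers. By Noetherian induction, we need only do so on a dense open subset of an integral base. By Corollary~\ref{fg}, the geometric generic fiber is generated in degrees at most some $d$. Let $\cR'\subset\cR$ be the subalgebra generated in these degrees. After shrinking $B$, it is flat with integral fibers, and $\cR'_b$ has the same Hilbert function as $\cR_b$.

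View theta functions as sections on a sufficiently large Schubert cell. By the Jacobian criterion, a transcendence basis at the generic point remains algebraically independent on an open subset of $B$. There the image of $\cR'_b\to\cR_b$ has the same Krull dimension as the domain $\cR'_b$. The map is therefore injective, and hence bijective.
\end{proof}

\subsection{Semistable bundles}

\begin{defn}
A $G$-bundle on a curve $C$ is \textsl{semistable} if some element of $\cR(C)$ of positive degree is nonzero at it. Two semistable bundles are \textsl{S-equivalent} if they have the same image in $\Proj\cR(C)$.
\end{defn}

The definition involves no choice of a representation of $G$. For smooth curves it gives the usual notions, and a bundle with semistable pullback to $\widetilde C$ is semistable.

\begin{corollary}\label{ss}
Suppose that $G$ is not of type $E_8$.
\begin{enumerate}
\item[\rm(i)] Semistability is open in families of curves and bundles. A family of semistable bundles defines a morphism to $\Proj\cR$, compatible with base change.
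\item[\rm(ii)] Let $C$ be a singular Weierstrass cubic, and let $\mathbb A^{r+1}$ be the base of the parabolic construction of \cite{FM}. Pullback identifies $\cR(C)$ with $\C[\mathbb A^{r+1}]$. Hence all the bundles over $\mathbb A^{r+1}-\{0\}$ are semistable, and their $\C^*$-orbits represent each S-equivalence class exactly once.
\end{enumerate}
\end{corollary}
\begin{proof}
Part (i) holds because, by Theorem~\ref{moduli}, every theta function on a fiber extends to a neighborhood.

For (ii), the level one theta function of $\PP^1$ cuts out the reduced divisor of nontrivial bundles. By \cite[\S4.3]{FM}, it pulls back to a coordinate on $\mathbb A^{r+1}$ of weight one, when the weights are normalized to be the $g_i$. So pullback carries $\cR_k(C)$ to polynomials of weighted degree $k$. It is injective, since the family is versal away from the origin \cite[\S4.1]{FM}. Both spaces have dimension $\#P_k$, the first by Theorem~\ref{main}. Hence pullback is an isomorphism.
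\end{proof}

\end{document}
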